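\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sch}{\mathfrak S}
\newcommand{\one}{\mathbf 1}
\newcommand{\gene}{\mathrm{gene}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\So}{\mathrm{Sogge}}
\newcommand{\cond}{\mathrm{cond}}
\newcommand{\tang}{\mathrm{tan}}
\newcommand{\nor}{\mathrm{nor}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\title{\scshape Sharp fermionic semiclassical $L^p$ estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal $L^p$ bounds for the density of $N$ orthonormal functions in a spectral window of width $h$ of $-h^2\Delta+V$, in dimension $d\ge2$. The bounds hold for every confining $C^{1,1}$ potential and contain no logarithm. They are attained for every such potential, every $p$ and every admissible $N$. This improves the estimates of Nguyen and settles the question of the optimal Schatten exponent. For $N=1$ we obtain the turning point endpoint estimate conjectured by Koch and Tataru, which was known for the harmonic oscillator, for general potentials.
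\end{abstract}

\tableofcontents

\section{Introduction}

Consider non-interacting fermions in $\R^d$, $d\ge2$, with one-body Hamiltonian
\[
P=-h^2\Delta+V,\qquad V(x)\to+\infty\ \text{ as }|x|\to\infty .
\]
Suppose that they occupy orthonormal states $u_j$ in the range of $\Pi_{E,h}=\one(|P-E|\le h)$, with occupation numbers $\lambda_j\ge0$. Their density matrix is $\gamma=\sum\lambda_j|u_j\rangle\langle u_j|$ and their spatial density is $\rho_\gamma=\sum\lambda_j|u_j|^2$. We ask how much this density can concentrate as $h\to0$, that is, for which exponents one has
\begin{equation}\label{eq:goal}
\|\rho_\gamma\|_{L^{q/2}(\Omega)}\le Ch^{-2s}\|\gamma\|_{\Sch^\alpha},
\qquad \|\gamma\|_{\Sch^\alpha}=\|(\lambda_j)\|_{\ell^\alpha}.
\end{equation}
The exponent $s$ measures the concentration of one particle. The case $\alpha=1$ follows from the one-body bound, and a larger $\alpha$ quantifies the effect of the exclusion principle.

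The answer depends on whether $\Omega$ contains turning points or critical points of $V$ at energy $E$. We write throughout
\[
\sigma=1-\frac2q,\qquad r=\frac2\sigma=2\Big(\frac q2\Big)',
\]
and, given $\varepsilon>0$, we distinguish three conditions.
\begin{center}
\renewcommand{\arraystretch}{1.45}
\begin{tabular}{|c|c|c|}\hline
Condition & Region $\Omega_\cond$ & Exponent $2s_\cond$\\ \hline
(gene) & $\R^d$ & $\max\{\frac{d\sigma}2,\ d\sigma-1\}$\\ \hline
(TP) & $\{|V-E|+|\nabla V|\ge\varepsilon\}$ & $\max\{\frac{(d-1)\sigma}2,\ \frac{2d\sigma-1}3,\ d\sigma-1\}$\\ \hline
(Sogge) & $\{|V-E|\ge\varepsilon\}$ & $\max\{\frac{(d-1)\sigma}2,\ d\sigma-1\}$\\ \hline
\end{tabular}
\end{center}
If $E$ is a regular value of $V$, then $\Omega_\TP=\R^d$ for small $\varepsilon$.

The one-body exponents in the table are due to Sogge \cite{So}, Koch and Tataru \cite{KT}, and Koch, Tataru and Zworski \cite{KTZ}. Two logarithms remained in \cite{KTZ}. The first, at $(d,q)=(2,\infty)$, was removed by Smith and Zworski \cite{SZ}. The second occurs in the case (TP) at $q=\frac{2(d+3)}{d+1}$. It is necessary when $d=1$, and Koch and Tataru conjectured that it is absent when $d\ge2$. For $V=|x|^2$ this was proved by Jeong, Lee and Ryu \cite{JLR} when $d\ge3$. When $d=2$ it was proved in 2026 by Xie and Zhang \cite{XZ} and, as reported there, independently by Jeong, Lee and Ryu. The arguments of \cite{JLR} and \cite{XZ} use Mehler's formula and separation of variables respectively. To our knowledge the endpoint was open for general potentials.

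Many-body cluster bounds were proved by Frank and Sabin \cite{FS2} on compact manifolds; see \cite{CNS} for nonsmooth metrics. Nguyen \cite[Thm.~1]{Ng} obtained \eqref{eq:goal} for smooth potentials of polynomial growth, with $s=s_\cond$ and with logarithmic factors for some $q$. She showed that her Schatten exponent is optimal in the case (Sogge), and left the cases (gene) and (TP) open. We show that in all three cases the optimal exponent is given by
\begin{equation}\label{eq:alpha}
\frac1{\alpha_\cond}=1-\frac{2s_\cond}{d-1},
\end{equation}
and that no logarithm is needed. In the case (Sogge) this is the exponent of \cite{FS2,Ng}. In the case (gene) it is strictly larger than the exponent of \cite{Ng} for all $2<q<\infty$; for $d=2$ this particular gain also follows from \cite{SZ} by interpolation. In the case (TP) it is strictly larger for $\frac{2(d+3)}{d+1}<q<\frac{2d}{d-2}$. For instance, at $q=\frac{2d}{d-2}$, $d\ge3$, the general bound of \cite{Ng} has $\alpha=1$, whereas we obtain $\alpha=\frac{d-1}{d-2}$. It was suggested in \cite[Sec.~4]{Ng} that $\alpha=1$ is sharp there, and that the general bound has a transition at $q=\frac{2(d+1)}{d-1}$. For Schr\"odinger operators neither is the case.

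Let us describe the proof. As in \cite{KT,SZ}, we cover $\R^d$ by balls on which the problem is either elliptic or of Sogge's type. The difficulty is to sum over the dyadic layers near the turning surface without loss.
\begin{itemize}
\item Section~\ref{sec:review} reviews Schatten spaces and introduces the covering. Section~\ref{sec:kernel} contains kernel bounds for time averages of the propagator. Section~\ref{sec:local} proves the estimate on one ball, by the interpolation method of \cite{FS1}.
\item Section~\ref{sec:tp} is the core of the paper. On each ball we split a function into two parts, according to whether its momentum is nearly tangent to the level sets of $V$. A Morawetz estimate shows that the tangential parts are square summable over all layers. The remaining parts do not see the caustics, and their interactions between distant layers decay geometrically.
\item Section~\ref{sec:clusters} deduces the bounds for spectral clusters and quasimodes, and Section~\ref{sec:optim} proves optimality.
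\end{itemize}
The idea of exploiting decay between distant layers is due to \cite{JLR}. A splitting into glancing and non-glancing modes appears, in polar coordinates, in \cite{XZ}. That a Morawetz multiplier controls tangential derivatives without a logarithm is classical for radial multipliers; see for instance \cite{PV}. We do not treat the more general symbols allowed in parts of \cite{KTZ,Ng}.

We now state the results. In the first two, $d\ge2$ and $V\in C^{1,1}_{\rm loc}(\R^d)$ is real and tends to $+\infty$.

\begin{main}[Spectral cluster estimates]\label{thm:1}
Let $I\subset\R$ be compact and $\varepsilon>0$. There is $C$ such that, for each of the three conditions, all $E\in I$, $0<h\le1$, $2\le q\le\infty$ and all $\gamma=\Pi_{E,h}\gamma\Pi_{E,h}\ge0$,
\[
\|\rho_\gamma\|_{L^{q/2}(\Omega_\cond)}\le Ch^{-2s_\cond}\|\gamma\|_{\Sch^{\alpha_\cond}} .
\]
\end{main}

\begin{main}[Optimality]\label{thm:2}
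Let $O$ be a neighbourhood of $x_0\in\R^d$ and $I$ a neighbourhood of $E_0\in\R$. Assume that
\[
\text{\rm(Sogge) }V(x_0)<E_0,\qquad
\text{\rm(TP) }V(x_0)=E_0,\qquad\text{or \rm(gene) }V(x_0)=E_0,\ \nabla V(x_0)=0 .
\]
There are $c,h_0>0$ such that for all $0<h\le h_0$, $2\le q\le\infty$ and integers $1\le N\le h^{1-d}$, one can find $E\in I$ and an orthogonal projection $\gamma\le\Pi_{E,h}$ of rank at most $N$ with
\[
\|\rho_\gamma\|_{L^{q/2}(O)}\ge c\,h^{-2s_\cond}N^{1/\alpha_\cond}.
\]
\end{main}

The rank of $\Pi_{E,h}$ is $O(h^{1-d})$, so Theorem~\ref{thm:2} covers all particle numbers. The regularity in Theorem~\ref{thm:1} cannot be lowered to $C^{1,\beta}$ with $\beta<1$. Indeed, the ground state for $V=|x|^{1+\beta}$ lives at the scale $h^{2/(3+\beta)}\ll h^{1/2}$, which violates the bound (gene) for $q$ close to $2$.

Theorem~\ref{thm:1} comes from a weighted inequality with no small parameter and no confinement. Let $U\in C^1(\R^d)$ be real, with $\nabla U$ Lipschitz of constant at most $M$. Then $H=-\Delta+U$ is essentially self-adjoint on $C_c^\infty$ \cite[Thm.~X.38]{RS}. Set
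\begin{equation}\label{eq:scales}
\ell=(1+|U|+|\nabla U|^2)^{1/2},\qquad v=(|U|+\ell^{2/3})^{1/2},\qquad \tau=v/\ell .
\end{equation}
One should think of $v$ as the local speed of a particle of energy zero, and of $\tau$ as the time over which this speed stays roughly constant. Define
\[
w_r=v^{\frac1r}\tau^{\frac{d+1}{2r}-\frac12}\quad(d+1\le r\le\infty),\qquad
w_r=v^{1-\frac dr}\quad(2\le r\le d+1).
\]

\begin{main}[Weighted estimates]\label{thm:3}
Let $d\ge2$, $2<q\le\infty$ and $\Pi=\one(|H|\le1)$. For all $\gamma=\Pi\gamma\Pi\ge0$,
\[
\|w_r^2\rho_\gamma\|_{L^{q/2}(\R^d)}\le C(d,q,M)\,\|\gamma\|_{\Sch^{\alpha_\So}} .
\]
\end{main}

Note that $w_d=1$ and $w_{d+3}=\ell^{1/(d+3)}$. For $U=|x|^2-\lambda^2$, the weight $w_r$ is comparable in the classically allowed region to the weight of \cite[Thm.~3]{KT}, where the estimate is proved for one function and one layer at a time. The version summed over the layers was conjectured in \cite[Rem.~3.1]{KT}, and proved in \cite{JLR} for the harmonic oscillator with $d\ge3$.

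\section{Review of density matrices and scales}\label{sec:review}

\subsection{Density matrices}

We write $\|\cdot\|$ for the $L^2$ norm and the operator norm, $\|\cdot\|_p$ for the $L^p$ norm, and $D=-i\nabla$. The $\Sch^\infty$ norm is the operator norm. The letter $W$ denotes a bounded function with compact support.

For a bounded operator $A$ we have $\int|W|^2\rho_{A\gamma A^*}=\|WA\sqrt\gamma\|_{\Sch^2}^2$. By H\"older's inequality, the estimate
\begin{equation}\label{eq:dual}
\|WA\|_{\Sch^{2\alpha'}}\le C\|W\|_r\quad\text{for all }W
\end{equation}
therefore implies $\|\rho_{A\gamma A^*}\|_{q/2}\le C^2\|\gamma\|_{\Sch^\alpha}$. We prove all upper bounds in the form \eqref{eq:dual}. Such bounds can be interpolated, since $WA$ is linear in $W$. For $r=2$ and $\alpha'=1$, \eqref{eq:dual} says that $\|A\|_{L^2\to L^\infty}\le C$. By \eqref{eq:alpha}, $2\alpha_\cond'=(d-1)/s_\cond$. In particular $2\alpha_\So'=2r$ when $r\ge d+1$.

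We use two standard results. The first is the Kato--Seiler--Simon inequality \cite[Thm.~4.1]{Si},
\begin{equation}\label{eq:KSS}
\|f(x)g(D)\|_{\Sch^r}\le\|f\|_r\|g\|_r,\qquad 2\le r<\infty .
\end{equation}
The second is the interpolation argument of \cite[Prop.~1]{FS1}.

\begin{lemma}\label{lem:interp}
Let $T_z$, $a_0\le\re z\le a_1$, be a bounded family of operators on $L^2(X)$, continuous in $z$ and analytic in the open strip. Assume that $\|T_z\|\le C_0$ for $\re z=a_0$ and $\|T_z\|_{L^1\to L^\infty}\le C_1$ for $\re z=a_1$. Then for $2\le r<\infty$ and $a=(1-\frac2r)a_0+\frac2ra_1$,
\[
\|W_1T_aW_2\|_{\Sch^r}\le C_0^{1-2/r}C_1^{2/r}\|W_1\|_r\|W_2\|_r .
\]
\end{lemma}

\subsection{Scales attached to the potential}\label{sec:scales}

Until the end of Section~\ref{sec:tp}, implicit constants depend only on $d$, $r$ and $M$. Let $U^\sharp$ be the convolution of $U$ with a fixed even mollifier. Then $U-U^\sharp$ and $\nabla U-\nabla U^\sharp$ are bounded. Replacing $U$ by $U^\sharp$ thus changes $\ell,v,\tau$ and the graph norm
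\[
\|u\|_H=\|u\|+\|Hu\|
\]
only by bounded factors. This is the reduction used in \cite{KT}. It allows us to assume in Sections~\ref{sec:scales}--\ref{sec:tp} that
\begin{equation}\label{eq:smooth}
U\in C^\infty(\R^d),\qquad |\partial^aU|\le C_a(d,M)\quad\text{for }|a|\ge2 .
\end{equation}

Besides \eqref{eq:scales} we use the local length and the local semiclassical parameter,
\[
L=v\tau=v^2/\ell,\qquad \hbar=(vL)^{-1}=\ell/v^3 .
\]
Directly from the definitions,
\begin{gather}
v\ge1,\quad \tau\le\sqrt2,\quad \hbar\le1,\quad |U|=(1-\hbar^{2/3})v^2,\quad (1-\tau^2)\ell^2\le|\nabla U|^2\le\ell^2,\notag\\
|\nabla\ell|\lesssim1,\qquad|\nabla v^2|\lesssim\ell,\qquad|\nabla L|\lesssim1,\qquad|\nabla\tau^2|\lesssim1/\ell .\label{eq:lip}
\end{gather}
Since $L$ is Lipschitz, for small $\delta>0$ there is a locally finite covering of $\R^d$ by balls $B=B(x_B,\delta L(x_B))$ with the following properties \cite[Sec.~1.4]{Ho}. The dilates $4B$ have bounded overlap. On $4B$ the functions $\ell,v,\tau,L,\hbar$ are within a factor $1.1$ of their values $\ell_B,v_B,\dots$ at $x_B$, and $|U-U(x_B)|\le v_B^2/8$. There is a partition of unity $\zeta_B\in C_c^\infty(B)$, and there are $\tilde\zeta_B\in C_c^\infty(2B)$ equal to $1$ on $B$, with derivatives of order $k$ of size $O(L_B^{-k})$. We drop the index $B$ when only one ball is involved.

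Fix a small $\hbar_0$, to be chosen in Section~\ref{sec:local}. We call $B$ \emph{allowed} if $\hbar_B\le\hbar_0$ and $U(x_B)<0$. Then
\[
|U+v_B^2|\le v_B^2/4\quad\text{on }4B .
\]
If $B$ is not allowed, then either $\hbar_B>\hbar_0$, or $U\ge v_B^2/2$ on $4B$.

Set
\[
[u]_B=\tau_B^{-1/2}\|u\|_{L^2(2B)}+\tau_B^{1/2}\|Hu\|_{L^2(2B)} .
\]
On $4B$ we have $|U|\lesssim v^2$ and $1/L\le v$. Caccioppoli's inequality gives
$\|\nabla u\|_{L^2(kB)}\lesssim v\|u\|_{L^2((k+1)B)}+v^{-1}\|Hu\|_{L^2((k+1)B)}$ for $k=1,2,3$. As $v^{-2}\le\tau$, it follows that
\begin{equation}\label{eq:cacc}
v^{-1}\|\nabla u\|_{L^2(B)}\lesssim\tau^{1/2}[u]_B,\qquad[\zeta_Bu]_B\lesssim[u]_B .
\end{equation}

\section{Dispersive estimates}\label{sec:kernel}

\subsection{The propagator}

The following form of the propagator is due to Fujiwara \cite{Fu}. We need constants that do not depend on $U(0)$ and $\nabla U(0)$, so we include a proof. It uses wave packets as in \cite[Sec.~2]{KT}.

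\begin{lemma}\label{lem:prop}
Assume \eqref{eq:smooth} and $|\nabla^2U|\le\epsilon$ with $\epsilon$ small, and fix $y\in\R^d$. For $\frac12\le t\le2$ the kernel of $e^{-itH}$ is $a(t,x)e^{iS(t,x)}$, where $S$ is real and
\begin{equation}\label{eq:HJ}
\partial_tS=-|\nabla S|^2-U,\qquad\partial_ta=i\Delta a-2\nabla S\cdot\nabla a-a\Delta S .
\end{equation}
The functions $a$ and $\nabla^2S$ and all their $x$-derivatives are bounded, uniformly in $y$, and
\begin{equation}\label{eq:S}
\nabla^2S=\frac{\rm Id}{2t}+O(\epsilon),\qquad\nabla S=\frac{x-y}{2t}+O\big(|\nabla U(x)|+\epsilon|x-y|\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $(x_t,\xi_t)$ solve $\dot x=2\xi$, $\dot\xi=-\nabla U(x)$ with initial value $(y,\eta)$. By Gronwall's lemma, its $\eta$-derivatives of positive order are bounded for $0\le t\le2$, with $\partial_\eta x_t=2t\,{\rm Id}+O(\epsilon)$ and $\partial_\eta\xi_t={\rm Id}+O(\epsilon)$. So for $t\ge\frac12$ the map $\eta\mapsto x_t$ is a diffeomorphism of $\R^d$ whose inverse has bounded derivatives. Define
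\[
S(t,x_t)=\Theta_t=\int_0^t\big(|\xi_s|^2-U(x_s)\big)ds .
\]
Then $\nabla S(t,x_t)=\xi_t$ and $S$ solves the Hamilton--Jacobi equation. This gives the claims about $\nabla^2S$. If $m=\sup_{s\le t}|\xi_s|$, then $|\dot\xi_s|\le|\nabla U(x_t)|+4\epsilon m$. The mean of $\xi_s$ over $[0,t]$ is $(x_t-y)/2t$, so $|\xi_s-(x_t-y)/2t|\le2|\nabla U(x_t)|+8\epsilon m$. This bounds $m$ and proves \eqref{eq:S}.

Put $\Phi=\Theta_t+\xi_t\cdot z$ with $z=x-x_t$. For any function $g(t,z)$,
\begin{equation}\label{eq:packet}
(i\partial_t-H)(e^{i\Phi}g)=e^{i\Phi}(i\partial_t+\Delta_z-Q_t)g,\qquad
Q_t(z)=U(x_t+z)-U(x_t)-\nabla U(x_t)\cdot z .
\end{equation}
Let $g_\eta$ solve $i\partial_tg=(-\Delta+Q_t)g$ with $g(0,z)=e^{-|z|^2}$. It is a Schwartz function, since $e^{-itH}$ preserves the Schwartz space \cite{Fu}. The commutator of $z^a\partial^b$ with $-\Delta+Q_t$ is a combination, with bounded coefficients, of operators $z^{a'}\partial^{b'}$ with $|a'|+|b'|\le|a|+|b|$. By Gronwall's lemma, $g_\eta(t)$ is bounded in the Schwartz space, uniformly in $y$, $\eta$ and $t\le2$.

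Since $\delta(x-y)=(2\pi)^{-d}\int e^{i\eta\cdot(x-y)}e^{-|x-y|^2}d\eta$, the kernel equals $ae^{iS}$ with
\[
a(t,x)=(2\pi)^{-d}\int e^{i(\Phi-S(t,x))}g_\eta(t,x-x_t)\,d\eta .
\]
Here $\nabla_x(\Phi-S)=\nabla S(t,x_t)-\nabla S(t,x)=O(|x-x_t|)$, and the higher derivatives are bounded. Changing variables from $\eta$ to $x_t$ shows that all $x$-derivatives of $a$ are bounded. The equation for $a$ is the Schr\"odinger equation for $ae^{iS}$.
\end{proof}

\subsection{Time averages}

Let $b$ range over a bounded set of smooth functions supported in $\{\frac12\le|t|\le2\}$, and put
\[
K_\theta=\int b(t/\theta)e^{-itH}dt .
\]

\begin{prop}\label{prop:kernel}
There are $\theta_0,c_0\in(0,1)$ such that the following holds for $0<\theta\le\theta_0$, $x,y\in\R^d$ and $F=|\nabla U(x)|$. In {\rm(ii)} and {\rm(iii)}, $v$ is a positive number with $\theta v^2\ge1$ and $|U(x)+v^2|\le v^2/4$.
\begin{itemize}
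\item[\rm(i)] If $\theta|U(x)|^{1/2}+\theta^2F\le c_0|x-y|$, then $|K_\theta(x,y)|\lesssim\theta|x-y|^{-d}$.
\item[\rm(ii)] If $\theta F\le c_0v$, then
\[
|K_\theta(x,y)|\lesssim\theta^{-\frac{d-1}2}v^{-1}\Big[\one\Big(c_0\le\frac{|x-y|}{\theta v}\le\frac1{c_0}\Big)+(\theta v^2)^{-1/2}\Big].
\]
\item[\rm(iii)] Let $v/(c_0\theta)\le F\le v^3$. Let $n$ belong to a bounded subset of $C_c^\infty(\R^d)$, with $n(\xi)=1$ whenever $\frac12\le|\xi|\le2$ and $|\xi\cdot\nabla U(x)|\le F/10$. Let $\zeta$ satisfy $|\partial^a\zeta|\lesssim(F/v^2)^{|a|}$ for all $a$. Then
\[
\big|\big[(1-n(D/v))\,\zeta K_\theta(\cdot,y)\big](x)\big|\lesssim\theta^{-d/2}(vF)^{-1/2}.
\]
\end{itemize}
\end{prop}

\begin{proof}
The dilation $x\mapsto\theta^{-1/2}x$ replaces $U$ by $\theta U(\theta^{1/2}\cdot)$, $v$ by $\theta^{1/2}v$ and $F$ by $\theta^{3/2}F$, and it multiplies the kernel by $\theta^{d/2-1}$. We may thus assume that $\theta=1$ and that Lemma~\ref{lem:prop} applies. Negative times follow by complex conjugation, so we restrict to $t\in[\frac12,2]$. Fix $x,y$ and write $\phi(t)=S(t,x)$, $\xi(t)=\nabla S(t,x)$. By \eqref{eq:HJ} and \eqref{eq:S},
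\begin{equation}\label{eq:phase}
\phi'=-|\xi|^2-U(x),\qquad\phi''=-2\xi\cdot\xi',\qquad\xi'=-\frac\xi t-\nabla U(x)+O(\epsilon|\xi|).
\end{equation}

\emph{Step 1. Integration by parts.} Let $v\ge1$ be any number with $|U(x)|\le2v^2$ and $F\le v^3$. Put
\[
z=v+|\xi(t)|,\qquad\omega^2=z(z+F),\qquad\omega_0^2=v(v+F).
\]
Then $1+|\xi|+F^{1/2}\lesssim\omega\lesssim z^2$. Give weight $1$ to $\nabla S$, weight $2$ to $\nabla U$, and weight $0$ to the bounded functions $\partial^\alpha a$ and $\partial^\beta S$, $\partial^\beta U$ with $|\beta|\ge2$. By \eqref{eq:HJ}, a time derivative raises the weight of a polynomial in these quantities by at most one. Hence $|\partial_t^ja|+|\partial_t^j\nabla^2S|\lesssim\omega^j$. From $\xi'=-2(\nabla^2S)\xi-\nabla U$ we get by induction
\[
|\partial_t^j\xi|\lesssim(z+F)\omega^{j-1}=\omega^{j+1}/z\qquad(j\ge1).
\]
Using $\omega\lesssim z^2$, we deduce $|\phi^{(j)}|\lesssim\omega^j$ for $j\ge2$, and $|\partial_t^jn(\xi/v)|\lesssim\omega^j$ for $j\ge0$.

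Let $g=(\omega_0+i\phi')^{-1}$. If $|\xi|\le2v$ then $\omega\lesssim\omega_0$, and otherwise $|\phi'|\gtrsim z^2\gtrsim\omega$. So $\omega|g|\lesssim1$, and hence $|g^{(j)}|\lesssim|g|\omega^j$. The operator $g(\omega_0+\partial_t)$ fixes $e^{i\phi}$. Integrating by parts $k$ times, we obtain
\begin{equation}\label{eq:ibp}
\Big|\int Ae^{i\phi}dt\Big|\lesssim\int_{\operatorname{supp}A}(\omega|g|)^kdt\qquad\text{for }A=ba\text{ or }A=ba\,(1-n(\xi/v)).
\end{equation}

\emph{Step 2. Proof of} (i). Since $a$ is bounded, we may assume that $v:=c_0|x-y|\ge1$. By \eqref{eq:S}, $|x-y|/8\le|\xi|\le2|x-y|$. So $\omega\lesssim|x-y|$ and $|\phi'|\gtrsim|x-y|^2$, and we apply \eqref{eq:ibp} with $k=d$.

\emph{Step 3. Proof of} (ii). Here and in Step 4 we take $k=2$ and set $J=\{t:|\phi'|\le v^2/4\}$. On $J$ we have $v^2/2\le|\xi|^2\le3v^2/2$, while off $J$ we have $|\phi'|\gtrsim z^2$. Therefore
\begin{equation}\label{eq:J}
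(\omega|g|)^2\lesssim\frac1{1+(\phi'/\omega_0)^2}\ \text{ on }J,\qquad(\omega|g|)^2\lesssim z^{-2}+Fz^{-3}\ \text{ off }J .
\end{equation}
If $F\le c_0v$, the complement of $J$ contributes $O(v^{-2})$. By \eqref{eq:S}, $J$ is empty unless $c_0v\le|x-y|\le v/c_0$. On $J$, \eqref{eq:phase} gives $\phi''\gtrsim v^2$. So $\phi'$ is injective on $J$, and $J$ contributes $O(\omega_0/v^2)=O(v^{-1})$.

\emph{Step 4. Proof of} (iii). Let $e=-\nabla U(x)/F$. We claim that
\begin{equation}\label{eq:short}
\int_{1/2}^2\langle\xi(t)/v\rangle^{-2}dt\lesssim v/F,
\end{equation}
and that $J$ lies in an interval $J'$ on which $|\xi|\lesssim v$, with constants independent of $c_0$. This is clear if $|\xi|>F$ throughout. Otherwise \eqref{eq:phase} and Gronwall's lemma give $|\xi|\lesssim F$ on $[\frac12,2]$. Then $(t\xi)'=tFe+O(\epsilon F)$, and both claims follow.

Write $n(D/v)f(x)=\int\check n(p)f(x-p/v)\,dp$, where $n(\xi)=\int\check n(p)e^{-ip\cdot\xi}dp$. Then
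\[
n(D/v)(\zeta ae^{iS})(x)=e^{i\phi}\int\check n(p)e^{-ip\cdot\xi/v}\Gamma(p)\,dp,
\]
with $\Gamma(p)=(\zeta a)(x-p/v)\exp\big(i[S(x-p/v)-S(x)+\xi\cdot p/v]\big)$. By Lemma~\ref{lem:prop}, the function $\check n\,(\Gamma-\Gamma(0))$ is $O(v^{-1}+Fv^{-3})$ in the Schwartz space. Hence
\[
(1-n(D/v))(\zeta ae^{iS})(x)=\zeta(x)\big(1-n(\xi/v)\big)ae^{i\phi}+O\big((v^{-1}+Fv^{-3})\langle\xi/v\rangle^{-2}\big).
\]
By \eqref{eq:short} the error integrates to $O(F^{-1}+v^{-2})$. This is $O((vF)^{-1/2})$ because $v\le F\le v^3$.

We apply \eqref{eq:ibp} to the main term. By \eqref{eq:J} and \eqref{eq:short}, the complement of $J$ contributes $O(v^{-2})$. At the points of $J$ that lie in the support of the amplitude, $|\xi\cdot e|\ge v/10$. On $J'$,
\[
\xi'\cdot e=F+O(v)>0,\qquad\phi''=-2F\,\xi\cdot e+O(v^2).
\]
So for small $c_0$ each of the sets $J'\cap\{\pm\xi\cdot e\ge v/10\}$ is an interval on which $\mp\phi''\gtrsim vF$. By \eqref{eq:J} each contributes $O(\omega_0/vF)=O((vF)^{-1/2})$.
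\end{proof}

We shall use these bounds through the following decomposition. Fix an even function $0\ne\chi_1\in C_c^\infty(-1,1)$ with $\hat\chi_1\ge0$, where $\hat f(\lambda)=\int f(t)e^{-it\lambda}dt$. Let $\chi(t)=e^{-|t|}\chi_1(t)$, so that
\[
\hat\chi(\lambda)\sim(1+\lambda^2)^{-1}.
\]
Let $\varphi\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$, and put $\beta(t)=\varphi(t)-\varphi(2t)$. For $0<\theta_1\le\theta_0$,
\begin{equation}\label{eq:dyadic}
\theta_1\hat\chi(\theta_1H)=\sum_{\theta=2^{-j}\theta_1,\ j\ge0}K_\theta,\qquad K_\theta=\int\chi(t/\theta_1)\beta(t/\theta)e^{-itH}dt .
\end{equation}
The series converges in norm, and Proposition~\ref{prop:kernel} applies uniformly to its terms.

\section{Elliptic and Sogge estimates}\label{sec:local}

\subsection{Statement of the result}

\begin{prop}\label{prop:local}
Let $d+1\le r<\infty$. Let $A_B$ be operators on $L^2(\R^d)$, indexed by some of the balls, such that $A_Bf\in H^2$ is supported in $2B$ and $\sum_B[A_Bf]_B^2\le\|f\|^2$ for all $f$. Then
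\[
\Big\|Ww_r\sum_BA_B\Big\|_{\Sch^{2r}}\lesssim\|W\|_r .
\]
\end{prop}

\subsection{Proof of Proposition \ref{prop:local}}

Let $\mathcal X_B$ be the Hilbert space of $H^2$ functions supported in $\overline{2B}$, with norm $\tau^{-1/2}\|(\tau H+i)u\|\sim[u]_B$. Let $J_B:\mathcal X_B\to L^2$ be the inclusion. We claim that
\begin{equation}\label{eq:oneball}
\|Ww_rJ_B\|_{\Sch^{2r}}\lesssim\|W\|_{L^r(2B)},\qquad d+1\le r\le\infty .
\end{equation}
This implies the proposition. Indeed, $Ww_r\sum A_B$ factors as
\[
L^2\longrightarrow\bigoplus\mathcal X_B\longrightarrow\bigoplus L^2(2B)\longrightarrow L^2 .
\]
The first map is bounded by assumption, and the last by bounded overlap. The middle map is block diagonal, with $\Sch^{2r}$ norm $\lesssim(\sum_B\|W\|_{L^r(2B)}^{2r})^{1/2r}\lesssim\|W\|_r$.

For $r=\infty$, \eqref{eq:oneball} is trivial. By interpolation it remains to prove, for $r=d+1$ and $W$ supported in $2B$, that
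\begin{equation}\label{eq:crit}
\|WJ_B\|_{\Sch^{2r}}\lesssim v^{-1/r}\|W\|_r .
\end{equation}

\emph{Step 1. Elliptic balls.} Let $\zeta\in C_c^\infty(3B)$ be a cutoff at the scale $L$, equal to $1$ on $2B$. Caccioppoli's inequality gives $\|(v^2-\Delta)\zeta u\|\lesssim\|(H+iv^2)u\|$. By \eqref{eq:KSS},
\begin{equation}\label{eq:ell}
\|W(H+iv^2)^{-1}\|_{\Sch^{2r}}\lesssim\|W(v^2-\Delta)^{-1}\|_{\Sch^r}\lesssim v^{-1-1/r}\|W\|_r .
\end{equation}
Suppose that $B$ is not allowed, and let $u\in\mathcal X_B$. If $\hbar>\hbar_0$, then $v^2\lesssim\tau^{-1}$. If $U\ge v^2/2$ on $2B$, then $v^2\|u\|\le2\|Hu\|$. In both cases $\|(H+iv^2)u\|\lesssim\tau^{-1/2}[u]_B\le v[u]_B$, and \eqref{eq:crit} follows from \eqref{eq:ell}.

\emph{Step 2. Allowed balls.} Take $\theta_1=c\tau$, with $c$ so small that $\theta_1\le\theta_0$ and $\theta_1|\nabla U|\le c_0v$ on $2B$. We fix $\hbar_0\le\min(c,1/30)$, so that $\theta_1v^2\ge1$. Since $\tau(1+\tau^2H^2)^{-1}\sim\theta_1\hat\chi(\theta_1H)$, it suffices to show that
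\begin{equation}\label{eq:crit2}
\|W\theta_1\hat\chi(\theta_1H)\overline W\|_{\Sch^r}\lesssim v^{-2/r}\|W\|_r^2 .
\end{equation}

We use \eqref{eq:dyadic}. The terms with $\theta<v^{-2}$ add up to $g(H)$, where $g$ is the Fourier transform of $\chi(t/\theta_1)\varphi(t/\theta_*)$ for some $\theta_*\sim v^{-2}$. The second derivative of this function is a measure of mass $O(v^2)$, so $|g(\lambda)|\lesssim v^2(\lambda^2+v^4)^{-1}$. By \eqref{eq:ell}, $g(H)$ obeys the bound \eqref{eq:crit2}.

The other terms add up to $T_0$, where
\[
T_z=(2^{z+1}-1)\sum_{v^{-2}\le\theta\le\theta_1}\theta^zK_\theta .
\]
Let $\re z=\frac{d-1}2$. By Proposition~\ref{prop:kernel}(ii), the kernel of $T_z$ is $O(v^{-1})$ on $2B\times2B$. Now let $\re z=-1$. We have $K_\theta=\frac1{2\pi}\int\hat\chi(\lambda)\,\theta\hat\beta(\theta(H-\lambda/\theta_1))\,d\lambda$, and for real $\lambda$
\[
\sum_\theta\theta^{z+1}\hat\beta(\theta\lambda)=\hat\beta(0)\sum_{\theta|\lambda|\le1}\theta^{z+1}+O(1).
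\]
The last sum is geometric, and becomes bounded after multiplication by $2^{z+1}-1$. As $\hat\chi\in L^1$, we get $\|T_z\|\lesssim1$. Lemma~\ref{lem:interp} with $X=2B$ and $r=d+1$ now gives \eqref{eq:crit2} for $T_0$. \qed

\section{$L^p$ estimates around turning points}\label{sec:tp}

\subsection{Statement of the result}

\begin{thm}\label{thm:res}
Let $d\ge2$ and $d+1\le r<\infty$, and let $U$ be as in Theorem~\ref{thm:3}. Then
\[
\|Ww_r(H+i)^{-1}\|_{\Sch^{2r}}\lesssim\|W\|_r .
\]
\end{thm}

As explained in Section~\ref{sec:scales}, we may assume \eqref{eq:smooth}.

\subsection{A Morawetz estimate}

On $\{\tau\le\frac12\}$ we have $|\nabla U|\sim\ell$. There we let $\nabla^\perp u$ be the component of $\nabla u$ orthogonal to $\nabla U$. The first bound below is essentially the $L^2$ estimate of \cite{KT}, which controls one layer at a time. The second controls the tangential derivative on all layers at once.

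\begin{lemma}\label{lem:mor}
For $u$ in the domain of $H$,
\begin{gather}
\sup_{\kappa>0}\frac1\kappa\int_{\{\tau\le\kappa\}}|u|^2\lesssim\|u\|_H^2,\label{eq:M1}\\
\int_{\{\tau\le1/2\}}\frac1\tau\Big(\one_{U<0}\,\frac{|\nabla^\perp u|^2}{v^2}+\big(\hbar^{2/3}+\one_{U\ge0}\big)|u|^2\Big)\lesssim\|u\|_H^2 .\label{eq:M2}
\end{gather}
\end{lemma}

\begin{proof}
We may take $u\in C_c^\infty$. Put $\mu=-U$. If $m\ge1$ satisfies $|\nabla m|\lesssim m^2$ and $\mu\lesssim m^2$ on the support of $u$, then pairing $Hu$ with $m^{-2}u$ gives
\begin{equation}\label{eq:grad}
\|m^{-1}\nabla u\|\lesssim\|u\|_H .
\end{equation}
Take a partition of unity $(\zeta)$ subordinate to boundedly overlapping balls $B(x_0,\delta'\ell(x_0))$, with $\delta'$ small. By \eqref{eq:grad} with $m=\ell$, we have $\sum\|\zeta u\|_H^2\lesssim\|u\|_H^2$. So we may assume that $u$ is supported in one such ball, and that this ball meets $\{\tau\le\frac12\}$. On it, $\ell\sim|\nabla\mu|\sim R$ and $|\mu|\lesssim R^2$, where $R=\ell(x_0)$.

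For a real function $f=f(\mu)$ let $Z=f\nabla\mu$ and $\psi=f\Delta\mu-f'|\nabla\mu|^2$. Integration by parts gives
\begin{align*}
\re\int Hu\,(2Z\cdot\nabla\bar u+\psi\bar u)=\int\Big\{&2\nabla Z(\nabla u,\nabla\bar u)+(\psi-\operatorname{div}Z)(|\nabla u|^2-\mu|u|^2)\\&+\big(Z\cdot\nabla\mu-\tfrac12\Delta\psi\big)|u|^2\Big\}.
\end{align*}
Since $\psi-\operatorname{div}Z=-2f'|\nabla\mu|^2$, the right side equals
\begin{equation}\label{eq:id}
\int\Big\{-2f'|\nabla\mu|^2|\nabla^\perp u|^2+(f+2\mu f')|\nabla\mu|^2|u|^2+2f\,\nabla^2\mu(\nabla u,\nabla\bar u)-\tfrac12\Delta\psi\,|u|^2\Big\}.
\end{equation}

Fix a smooth nonincreasing function $\Psi$, constant on $(-\infty,-1]$ and equal to $(2+s)^{-1/2}$ for $s\ge0$. Let $C_1\ge1$ be a large constant and $C_1R^{1/3}\le\lambda\le C_1R$. Take
\[
f(\mu)=(R\lambda)^{-1}\Psi(\mu/\lambda^2),\qquad m=(\lambda^2+\mu_+)^{1/2}.
\]
For $s\ge0$ we have $\Psi+2s\Psi'=2(2+s)^{-3/2}$. Hence
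\[
|f^{(j)}|\lesssim R^{-1}m^{-1-2j},\qquad f+2\mu f'\gtrsim R^{-1}\lambda^2m^{-3},\qquad-f'\gtrsim R^{-1}m^{-3}\one_{\mu>0}.
\]
As $m^3\ge R$, the bound \eqref{eq:grad} applies to $m$, and $|Z|\lesssim1/m$, $|\psi|\lesssim1$. So \eqref{eq:id} is $O(\|u\|_H^2)$. Its third term is also $O(\|u\|_H^2)$, since $m\lesssim R$ gives $f\lesssim m^{-2}$. By \eqref{eq:smooth},
\[
\Delta\psi=-f'''|\nabla\mu|^4+O(1),\qquad|f'''||\nabla\mu|^4\lesssim R^3m^{-7}\le C_1^{-6}R\lambda^2m^{-3}.
\]
For $C_1$ large, the $f'''$ term is absorbed by the second term of \eqref{eq:id}. We obtain
\[
\int\frac R{m^3}\Big(\one_{\mu>0}|\nabla^\perp u|^2+\lambda^2|u|^2\Big)\lesssim\|u\|_H^2 .
\]

Take $\lambda=C_1R^{1/3}$. Where $\mu>0$ we have $m\sim v$, and where $\mu\le0$ we have $m=\lambda\lesssim v$. This gives \eqref{eq:M2}. For \eqref{eq:M1} we may assume that $\kappa\le\frac12$ and that $\{\tau\le\kappa\}$ meets the ball, which forces $\kappa R\gtrsim R^{1/3}$. Take $\lambda=C_1\max(\kappa R,R^{1/3})\sim\kappa R$. Then $m\sim\lambda$ on $\{\tau\le\kappa\}$, and \eqref{eq:M1} follows.
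\end{proof}

\subsection{Proof of Theorem \ref{thm:res}}

\paragraph{Notation.}
Let $K=\theta_0\hat\chi(\theta_0H)$ and $G=K^{1/2}$. Then $\|Gf\|_H\lesssim\|f\|$, and it suffices to estimate $Ww_rG=\sum_BWw_r\zeta_BG$. Only finitely many balls are involved.

Fix a small $\tau_0\le\frac14$. We call $B$ a \emph{turning ball} if it is allowed and $\tau_B\le\tau_0$. Let $\tau_j=2^{-j}$, let $\mathcal L_j$ be the set of turning balls with $\tau_j\le\tau_B<2\tau_j$, and let $X_j=\bigcup_{B\in\mathcal L_j}2B$. The layers $X_j$ and $X_k$ are disjoint if $|j-k|\ge2$. By \eqref{eq:M1},
\begin{equation}\label{eq:layer}
\sum_{B\in\mathcal L_j}[u]_B^2\lesssim\|u\|_H^2\qquad\text{for each }j .
\end{equation}

For a turning ball let $e_B=\nabla U(x_B)/|\nabla U(x_B)|$. On $2B$,
\begin{equation}\label{eq:dir}
\big|\nabla U/|\nabla U|-e_B\big|\lesssim L_B/\ell_B=\tau_B^2 .
\end{equation}
Fix $n_1\in C_c^\infty(\frac13,3)$ equal to $1$ on $[\frac12,2]$, and $n_2\in C_c^\infty(-\frac14,\frac14)$ equal to $1$ on $[-\frac15,\frac15]$. Let $n_B(\xi)=n_1(|\xi|)\,n_2(\xi\cdot e_B)$. For $\tau_0$ small, $n_B$ satisfies the hypothesis of Proposition~\ref{prop:kernel}(iii) at every $x\in2B$. We split
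\[
\zeta_B=A_B^\tang+A_B^\nor,\qquad A_B^\tang=\tilde\zeta_B\,n_B(D/v_B)\,\zeta_B,\qquad A_B^\nor=\tilde\zeta_B\big(1-n_B(D/v_B)\big)\zeta_B .
\]

\paragraph{Step 0. Balls that are not turning balls.}
For such a ball, either $\tau_B>\tau_0$, or $2B\subset\{\tau\le\frac12\}$ and $\hbar^{2/3}+\one_{U\ge0}\gtrsim1$ on $2B$. By \eqref{eq:M2}, the sum of $[u]_B^2$ over these balls is $O(\|u\|_H^2)$. By \eqref{eq:cacc}, Proposition~\ref{prop:local} applies to the operators $\zeta_BG$, and gives the required bound for their sum.

\paragraph{Step 1. The tangential part.}
We claim that, for a turning ball,
\begin{equation}\label{eq:tan}
[A_B^\tang u]_B^2\lesssim\int_{2B}\Big\{\frac1\tau\Big(\frac{|\nabla^\perp u|^2}{v^2}+\hbar^2|u|^2\Big)+|u|^2+|Hu|^2\Big\}.
\end{equation}
By \eqref{eq:M2} the right side is summable over all turning balls. So Proposition~\ref{prop:local} will give the required bound for $\sum_BA_B^\tang G$.

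Let $\nabla_B^\perp$ be the gradient in the directions orthogonal to $e_B$, and put
\[
\mathcal E=v^{-1}\|\nabla_B^\perp u\|_{L^2(B)}+\hbar\|u\|_{L^2(B)} .
\]
The support of $n=n_B$ is at a fixed positive distance from the line $\R e_B$. Let $a$ be one of $n$, $\xi_in$, $\partial_in$, and let $\zeta'$ be one of $\zeta$, $L\partial_i\zeta$, $L^2\Delta\zeta$. By Plancherel's theorem,
\begin{equation}\label{eq:planch}
\|a(D/v)\zeta'u\|\lesssim v^{-1}\|\nabla_B^\perp(\zeta'u)\|\lesssim\mathcal E .
\end{equation}
In particular $\|A_B^\tang u\|\lesssim\mathcal E$. With $\mathsf n=n(D/v)$,
\[
\tau HA_B^\tang u=-\tau[\Delta,\tilde\zeta]\mathsf n\zeta u-\tau\tilde\zeta\mathsf n[\Delta,\zeta]u+\tau\tilde\zeta[U,\mathsf n]\zeta u+\tau\tilde\zeta\mathsf n\zeta Hu .
\]
We have $\tau v/L=1$ and $\tau/L^2=\hbar\le1$. So the first term is $O(\mathcal E)$ by \eqref{eq:planch}. The same holds for the second, once we write $[\Delta,\zeta]u=2\operatorname{div}(u\nabla\zeta)-u\Delta\zeta$.

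In the third term, split $U$ into its affine Taylor polynomial at $x_B$ and a remainder $U_2$. Since $[x_i,\mathsf n]=iv^{-1}(\partial_in)(D/v)$ and $\tau|\nabla U(x_B)|\le v$, the affine part contributes $O(\mathcal E)$. On $2B$ we have $|\nabla U_2|\lesssim L$. So Schur's test gives $\tau\|\tilde\zeta[U_2,\mathsf n]\zeta\|\lesssim\tau L/v=\tau^2$. Altogether,
\[
[A_B^\tang u]_B\lesssim\tau^{-1/2}\mathcal E+\|u\|_{L^2(B)}+\|Hu\|_{L^2(B)} .
\]
Finally, \eqref{eq:dir} and \eqref{eq:cacc} give $v^{-1}\|\nabla_B^\perp u\|_{L^2(B)}\le v^{-1}\|\nabla^\perp u\|_{L^2(B)}+C\tau^{5/2}[u]_B$. This proves \eqref{eq:tan}.

\paragraph{Step 2. The normal part on one layer.}
Put $A_j=\sum_{B\in\mathcal L_j}A_B^\nor$ and $W_j=W\one_{X_j}$. By \eqref{eq:cacc}, \eqref{eq:layer} and Step 1, we have $\sum_{B\in\mathcal L_j}[A_B^\nor u]_B^2\lesssim\|u\|_H^2$. Hence, using Proposition~\ref{prop:local} for the second bound,
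\begin{equation}\label{eq:diag}
\|A_jG\|\lesssim\tau_j^{1/2},\qquad\|Ww_rA_jG\|_{\Sch^{2r}}\lesssim\|W_j\|_r .
\end{equation}

\paragraph{Step 3. The normal part on two distant layers.}
We claim that there is $j_0$ such that, for $j\ge k+j_0$,
\begin{equation}\label{eq:off}
|(A_jKA_k^*)(x,y)|\lesssim\big(v(x)v(y)\big)^{-1/2}\tau_k^{-\frac{d-1}2}.
\end{equation}
Fix $B\in\mathcal L_j$ and $B'\in\mathcal L_k$. The operator $(A_{B'}^\nor)^*$ is uniformly bounded from $L^1$ to $L^1(B')$. By bounded overlap and \eqref{eq:dyadic} with $\theta_1=\theta_0$, it is enough to show that
\begin{equation}\label{eq:off2}
(v_Bv_{B'})^{1/2}\sum_\theta\sup_{y\in B'}\|A_B^\nor K_\theta(\cdot,y)\|_\infty\lesssim\tau_k^{-\frac{d-1}2}.
\end{equation}
Let $\bar\ell=\max(\ell_B,\ell_{B'})$. Then
\[
(v_Bv_{B'})^{1/2}\lesssim\tau_k\bar\ell,\qquad\tau_k^3\bar\ell^2\gtrsim\hbar_{B'}^{-1}\ge1 .
\]
Moreover, for $x\in B$ and $y\in B'$,
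\[
|x-y|\gtrsim\tau_k^2\bar\ell .
\]
Indeed, if $|x-y|$ is a small multiple of $\bar\ell$, then $\ell\sim\bar\ell$ on the segment $[x,y]$, and we use the bound on $\nabla\tau^2$ in \eqref{eq:lip}. Otherwise the inequality is obvious. Note also that $A_B^\nor$ is uniformly bounded from $L^\infty(B)$ to $L^\infty$.

Suppose first that $\ell_{B'}\ge C_2\ell_B$, with $C_2$ large. Since $\ell$ is Lipschitz, $|x-y|\gtrsim\bar\ell$. So Proposition~\ref{prop:kernel}(i) applies for every $\theta$, and the left side of \eqref{eq:off2} is $\lesssim\tau_k\bar\ell^{\,1-d}\lesssim1$.

Suppose now that $\ell_{B'}\le C_2\ell_B$. Let $c$ be small. For $\theta\le c\tau_k$ and $x\in B$ we have $\theta|U(x)|^{1/2}+\theta^2|\nabla U(x)|\lesssim c\tau_k^2\bar\ell$, so Proposition~\ref{prop:kernel}(i) applies again. These terms contribute at most a constant times
\[
\tau_k\bar\ell\cdot\tau_k(\tau_k^2\bar\ell)^{-d}=\tau_k^{-\frac{d-1}2}(\tau_k^3\bar\ell^2)^{-\frac{d-1}2}\lesssim\tau_k^{-\frac{d-1}2}.
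\]
For $\theta>c\tau_k$ and $x\in2B$ we have $\theta|\nabla U(x)|/v_B\gtrsim c\,2^{j-k}$, and $|\nabla U(x)|\le v_B^3$. If $j_0$ is large, Proposition~\ref{prop:kernel}(iii) applies with $v=v_B$ and $\zeta=\zeta_B$. These terms contribute at most a constant times
\[
(v_Bv_{B'})^{1/2}\,\tau_k^{-d/2}(v_B\ell_B)^{-1/2}\lesssim\tau_k^{-\frac{d-1}2},
\]
because $v_{B'}\sim\tau_k\ell_{B'}\lesssim\tau_k\ell_B$. This proves \eqref{eq:off2}, and hence \eqref{eq:off}.

\paragraph{Step 4. The final summation.}
Let $p_0=\tau^{-1/2}$ and $p_1=v^{1/2}\tau^{(d-1)/4}$, so that $w_r=p_0^{1-2/r}p_1^{2/r}$. For $j\ge k+j_0$ consider
\[
T_z=p_0^{1-z}p_1^z\,A_jKA_k^*\,p_0^{1-z}p_1^z
\]
on $L^2(\operatorname{supp}W)$. For $\re z=0$ it is bounded, by the first part of \eqref{eq:diag}. For $\re z=1$ its kernel is $O((\tau_j/\tau_k)^{(d-1)/4})$, by \eqref{eq:off}. Lemma~\ref{lem:interp} yields
\begin{equation}\label{eq:decay}
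\|Ww_rA_jKA_k^*w_r\overline W\|_{\Sch^r}\lesssim2^{-\frac{d-1}{2r}|j-k|}\|W_j\|_r\|W_k\|_r .
\end{equation}
The same bound holds for $k\ge j+j_0$ by taking adjoints, and for $|j-k|<j_0$ by \eqref{eq:diag} and H\"older's inequality.

Fix $m=k-j$ and the parity of $j$. The corresponding operators in \eqref{eq:decay} have mutually orthogonal ranges, and so do their adjoints. Thus the $r$-th powers of their Schatten norms add up, and
\[
\Big\|Ww_r\sum_jA_jG\Big\|_{\Sch^{2r}}^2\lesssim\sum_{m\in\Z}2^{-\frac{d-1}{2r}|m|}\Big(\sum_j\|W_j\|_r^r\|W_{j+m}\|_r^r\Big)^{1/r}\lesssim\|W\|_r^2 .
\]
This is where $d\ge2$ and $r<\infty$ are used. Together with Steps 0 and 1, it proves Theorem~\ref{thm:res}. \qed

\section{Applications to spectral clusters}\label{sec:clusters}

\subsection{Proof of Theorem \ref{thm:3}}

We return to a potential $U$ as in Theorem~\ref{thm:3}, not necessarily smooth. That theorem is the case $O=\R^d$, $A_k=H^k\Pi$ of the following lemma.

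\begin{lemma}\label{lem:full}
Let $O\subset\R^d$ be measurable. Let $A_0,\dots,A_d$ be operators with $\|A_kf\|_H\lesssim\|f\|$, such that $HA_kf=A_{k+1}f$ within distance $1$ of $O$ for $k<d$. Then for $2\le r<\infty$ and $W$ supported in $O$,
\[
\|Ww_rA_0\|_{\Sch^{2\alpha'_\So}}\lesssim\|W\|_r .
\]
\end{lemma}

\begin{proof}
For $r\ge d+1$ this follows from Theorem~\ref{thm:res}. With $q_c=\frac{2(d+1)}{d-1}$, that theorem also gives $\|v^{1/(d+1)}A_kf\|_{q_c}\lesssim\|f\|$ for all $k$.

Let $x\in O$, $v=v(x)$ and $\|f\|=1$. For a small $c$, set $u_k(p)=v^{-2k}(A_kf)(x+cp/v)$ for $|p|<1$. Since $1/v\le L$, we have $\Delta u_k=bu_k-c^2u_{k+1}$ with $|b|\lesssim1$, and
\[
\|u_k\|_{L^{q_c}(|p|<1)}\lesssim v^{\frac d{q_c}-\frac1{d+1}}=v^{\frac d2-1}.
\]
If $u_k$ and $u_{k+1}$ are bounded in $L^a$ on a ball, with $2\le a<\infty$, then interior regularity and Sobolev's embedding bound $u_k$ in $L^{a_1}$ on a smaller ball, where $1/a_1=\max(0,1/a-1/d)$. After at most $d$ steps we get $|A_0f(x)|\lesssim v(x)^{d/2-1}$. This is the case $r=2$.

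For $2\le r\le d+1$ we have $\|W/w_r\|_r=\|W/v\|_{L^r(v^ddx)}$, and $1/\alpha'_\So$ is affine in $1/r$. So this range follows by interpolation.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}

Write $\Pi=\Pi_{E,h}$ and $s=s_\cond$. We prove that
\begin{equation}\label{eq:dual1}
\|W\Pi\|_{\Sch^{(d-1)/s}}\lesssim h^{-s}\|W\|_r\qquad\text{for }W\text{ supported in }\Omega_\cond .
\end{equation}
Choose $R$ such that $V\ge\max I+1$ for $|x|\ge R$.

\paragraph{The forbidden region.}
Let $u=\Pi u$ with $\|u\|=1$. Let $\zeta$ be a smooth cutoff vanishing for $|x|\le R$ and equal to $1$ for $|x|\ge R+1$. Pairing $(P-E)u$ with $\zeta^2u$ gives $\|\zeta u\|^2\le h\|\zeta u\|+Ch^2$, so $\|\zeta u\|\lesssim h$. The same bound holds for $\tilde u=e^{P-E}u$. By Trotter's formula,
\begin{equation}\label{eq:heat}
0\le e^{-t(P-\min V)}(x,y)\le e^{th^2\Delta}(x,y).
\end{equation}
Hence $|u|\lesssim e^{h^2\Delta}|\tilde u|\lesssim h^{1-d/2}$ for $|x|\ge R+2$. Interpolating between $r=\infty$ and $r=2$, we get for $W$ supported in $\{|x|\ge R+2\}$
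\begin{equation}\label{eq:ext}
\|W\Pi\|_{\Sch^r}\lesssim h^{1-d/r}\|W\|_r .
\end{equation}
This implies \eqref{eq:dual1} for such $W$, because $d/r-1\le s\le(d-1)/r$.

\paragraph{The ball $\{|x|\le R+2\}$.}
Now let $\zeta\in C_c^\infty$ equal $1$ for $|x|\le R+3$. Let $\tilde V\in C^{1,1}$ have compact support and agree with $V$ near the support of $\zeta$. In the variable $y=h^{-1/2}x$,
\[
\frac{-h^2\Delta+\tilde V-E}h=-\Delta_y+U=H,\qquad U(y)=\frac{\tilde V(h^{1/2}y)-E}h,
\]
and $M$ is independent of $h$ and $E$. Since $\|h\nabla\Pi\|\lesssim1$, the rescaled operators $A_k=\zeta\,((P-E)/h)^k\Pi$ satisfy the hypotheses of Lemma~\ref{lem:full} on the ball. Undoing the scaling,
\[
\|W\Pi\|_{\Sch^{(d-1)/s_\So}}\lesssim h^{-\frac d{2r}}\|W/w_r\|_r .
\]
On the ball, $\ell^2=1+(|V-E|+|\nabla V|^2)/h$. Thus $v\lesssim h^{-1/2}$ everywhere, $\ell\gtrsim h^{-1/2}$ on $\Omega_\TP$, and $v\gtrsim h^{-1/2}$ on $\Omega_\So$. We obtain \eqref{eq:dual1} at the following points, at each of which $s_\cond=s_\So$.
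\begin{center}
\renewcommand{\arraystretch}{1.45}
\begin{tabular}{|c|c|c|c|c|}\hline
$q$ & $r$ & $w_r$ & Region & $2s$\\ \hline
$\infty$ & $2$ & $v^{1-d/2}$ & $\R^d$ & $d-1$\\ \hline
$\frac{2d}{d-2}$ & $d$ & $1$ & $\R^d$ & $1$\\ \hline
$\frac{2(d+1)}{d-1}$ & $d+1$ & $v^{1/(d+1)}$ & $\Omega_\So$ & $\frac{d-1}{d+1}$\\ \hline
$\frac{2(d+3)}{d+1}$ & $d+3$ & $\ell^{1/(d+3)}$ & $\Omega_\TP$ & $\frac{d-1}{d+3}$\\ \hline
\end{tabular}
\end{center}
Together with the trivial case $q=2$, these are all the vertices of the piecewise affine functions $1/r\mapsto s_\cond$. The reciprocal of the Schatten exponent in \eqref{eq:dual1} is linear in $s$, so interpolation gives \eqref{eq:dual1} for all $q$, with a uniform constant. \qed

\subsection{Quasimodes}

\begin{cor}\label{cor:quasi}
In the setting of Theorem~\ref{thm:1}, let $k\ge0$ be an integer with $2k+2>d(\frac12-\frac1q)$, and let $A=(1+|P-E|)^{-k}\big(1+(P-E)^2/h^2\big)^{-1/2}$. Then for all $\gamma\ge0$,
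\[
\|\rho_{A\gamma A}\|_{L^{q/2}(\Omega_\cond)}\lesssim h^{-2s_\cond}\|\gamma\|_{\Sch^{\alpha_\cond}} .
\]
\end{cor}

\begin{proof}
Let $P_1=P-\min V+1$. By the spectral theorem,
\[
A^2\lesssim\sum_{|jh|\le\varepsilon/2}\langle j\rangle^{-2}\Pi_{E+jh,h}+h^2P_1^{-2k-2}.
\]
We multiply by $W$ and $\overline W$ and take the $\Sch^{\alpha'_\cond}$ norm. The sum is controlled by \eqref{eq:dual1} with $\varepsilon/2$ in place of $\varepsilon$. By \eqref{eq:heat} and interpolation, $\|We^{-tP_1}\|_{\Sch^r}\lesssim e^{-t}(th^2)^{-d/2r}\|W\|_r$. Integrating against $t^kdt$ gives $\|WhP_1^{-k-1}\|_{\Sch^r}\lesssim h^{1-d/r}\|W\|_r$. This suffices, as in \eqref{eq:ext}.
\end{proof}

\begin{rmk}
One can take $k=0$ for all $q$ if $d\le3$, and for $q<\frac{2d}{d-4}$ if $d\ge4$. In this range the quasimode estimates of \cite[Thm.~2]{Ng} hold with the exponents \eqref{eq:alpha}, without logarithms and without any phase space localization. Suppose next that $V$ is smooth with polynomial growth as in \cite{Ng}, and that $\chi\in C_c^\infty(\R^{2d})$. By the symbolic calculus, $\chi^{\rm w}(x,hD)(1+(P-E)^2/h^2)^{-1/2}$ is $A$ times a uniformly bounded operator, for every $k$. So the microlocalized estimates hold on $\Omega_\cond$ with these exponents for all $q$.
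\end{rmk}

\section{Optimality}\label{sec:optim}

We prove Theorem~\ref{thm:2}. Put $\nu=hN^{1/(d-1)}\in[h,1]$. By \eqref{eq:alpha},
\[
h^{-2s_\cond}N^{1/\alpha_\cond}=N\nu^{-2s_\cond}.
\]
Replacing $N$ by a smaller comparable integer, we may assume that $\nu\le\nu_0$ for a small constant $\nu_0$. Since $2s_\cond$ is a maximum of affine functions of $\sigma$, it suffices to give one example for each of them. In the cases (TP) and (gene), the examples that require $V(x_0)<E_0$ are also available, after increasing $E_0$ slightly inside $I$. The examples are many-body versions of the zonal functions and Gaussian beams of \cite{KT,KTZ,Ng}.

\subsection{From quasimodes to spectral clusters}

\begin{lemma}\label{lem:transfer}
Let $0<\kappa\le1\le b$ and $\lambda\in\R$. Let $f_1,\dots,f_N\in H^2$ be supported in a bounded set $Y$, with
\[
\sum|f_i\rangle\langle f_i|\le b,\qquad\|f_i\|\ge1,\qquad\|(P-\lambda)f_i\|\le bh/\kappa .
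\]
Then there are $E$ with $|E-\lambda|\le C_bh/\kappa$ and a projection $\gamma\le\Pi_{E,h}$ of rank at most $N$ such that $\|\rho_\gamma\|_{L^{q/2}(Y)}\ge c_bN\kappa|Y|^{-\sigma}$.
\end{lemma}

\begin{proof}
We have $\|\one(|P-\lambda|\le2bh/\kappa)f_i\|^2\ge\frac34$. Cover this energy interval by $O(b/\kappa)$ windows of width $2h$. One of them satisfies $\sum\|\Pi_{E,h}f_i\|^2\gtrsim N\kappa/b$. Let $\gamma$ be the projection onto the span of the $\Pi_{E,h}f_i$. Then $\gamma f_i=\Pi_{E,h}f_i$. Since $\sum|f_i\rangle\langle f_i|\le b\one_Y$,
\[
b\int_Y\rho_\gamma=b\Tr(\gamma\one_Y)\ge\sum\|\gamma f_i\|^2\gtrsim N\kappa/b .
\]
H\"older's inequality concludes the proof.
\end{proof}

\subsection{Concentration around a point}

Fix a small $\eta>0$ and then a large $\Lambda$. Let $Y$ be a cube of side $l$ centred at $x_0$, and let $v>0$ be a number such that
\begin{equation}\label{eq:cube}
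lv=\Lambda\nu,\qquad l\le v,\qquad|V-V(x_0)|\le\eta v^2/4\ \text{ on }Y .
\end{equation}
Put $E_*=V(x_0)+v^2$. We claim that there are $E$ with $|E-E_*|\le2\eta v^2$ and a projection $\gamma\le\Pi_{E,h}$ of rank at most $N$ such that
\begin{equation}\label{eq:cubebound}
\|\rho_\gamma\|_{L^{q/2}(Y)}\gtrsim N\,l^{1-d\sigma}/v .
\end{equation}

In the proof of this claim, constants may depend on $\eta$ but not on $\Lambda$. Let $\hbar=h/(lv)\le1/\Lambda$ and $J=[E_*-\eta v^2,E_*+\eta v^2]$. Let $P_Y$ be the operator $P$ on $Y$ with periodic boundary conditions. By the min-max principle, $\one_J(P_Y)$ has rank $O(\hbar^{-d})$.

Let $0\le\zeta\le1$ be a fixed nonzero cutoff, rescaled to have its support in the interior of $Y$. For $\Lambda$ large there are $\gtrsim\hbar^{-d}$ orthonormal periodic plane waves $e_\xi=l^{-d/2}e^{i\xi\cdot x/h}$ with $||\xi|^2-v^2|\le\eta v^2/4$. For each of them,
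\[
\|(P_Y-E_*)\zeta e_\xi\|\le(\eta/2+C\hbar)v^2\|\zeta e_\xi\|\le\tfrac23\eta v^2\|\zeta e_\xi\|,
\]
so $\|\one_J(P_Y)\zeta e_\xi\|\gtrsim1$. Hence $\|\zeta\one_J(P_Y)\|_{\Sch^2}^2\gtrsim\hbar^{-d}$. In view of the rank bound, there are $\gtrsim\hbar^{-d}$ orthonormal eigenfunctions $\phi$ of $P_Y$ with eigenvalue in $J$ and $\|\zeta\phi\|\gtrsim1$.

For some $\lambda\in J$, at least $c\hbar^{1-d}=c\Lambda^{d-1}N\ge N$ of them have their eigenvalue within $\hbar v^2$ of $\lambda$. They satisfy $\|h\nabla\phi\|\lesssim v$, and hence $\|(P-\lambda)\zeta\phi\|\lesssim\hbar v^2=hv/l$. Lemma~\ref{lem:transfer} with $\kappa=l/v$, applied to a constant multiple of the functions $\zeta\phi$, proves the claim.

We apply \eqref{eq:cubebound} in three ways. In each of them, \eqref{eq:cube} holds, $Y\subset O$ and $E\in I$, provided $\eta$, then $c$, then $\nu_0$ are small enough.
\begin{itemize}
\item If $V(x_0)<E_0$, take $v^2=E_0-V(x_0)$, so that $l\sim\nu$. The lower bound is $N\nu^{-(d\sigma-1)}$.
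\item If $V(x_0)=E_0$, take $l=cv^2$, so that $v\sim\nu^{1/3}$. The lower bound is $N\nu^{-(2d\sigma-1)/3}$.
\item If moreover $\nabla V(x_0)=0$, take $l=cv$, so that $v\sim\nu^{1/2}$. The lower bound is $N\nu^{-d\sigma/2}$.
\end{itemize}

\subsection{Concentration around a curve}

It remains to obtain the lower bound $N\nu^{-(d-1)\sigma/2}$ when $V(x_0)<E_0$. Choose $N$ points $m=(m',m'')\in\Z^{d-1}\times\Z^{d-1}$ with $h^{1/2}|m|\lesssim\nu^{1/2}$. Let $z_m(t)=(x_m(t),\xi_m(t))$ be the trajectory of $|\xi|^2+V$ with
\[
x_m(0)=x_0+(0,h^{1/2}m'),\qquad\xi_m(0)=(k_m,h^{1/2}m''),
\]
where $k_m>0$ is chosen so that the energy is $E_0$. For a small fixed $t_0$ and times up to $2t_0$, the flow is bi-Lipschitz and the first component of $\dot x_m$ is $\sim1$. Hence for $|t|,|t'|\le t_0$,
\begin{equation}\label{eq:sep}
|z_m(t)-z_n(t')|\gtrsim|z_m(t-t')-z_n(0)|\gtrsim|t-t'|+h^{1/2}|m-n| .
\end{equation}
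Indeed, the first position coordinate gives the term $|t-t'|$, and the triangle inequality then gives the other.

Let $\chi\in C_c^\infty(-t_0,t_0)$ and $g\in C_c^\infty(B(0,\delta))$ be nonnegative and equal to $1$ near $0$, with $\delta$ small. Define
\[
f_m=h^{-\frac{d+1}4}\int\chi(t)\psi_m(t)\,dt,\qquad\psi_m(t,x)=e^{i\Phi_m/h}g\Big(\frac{x-x_m(t)}{h^{1/2}}\Big),
\]
where $\Phi_m=2\int_0^t|\xi_m|^2+\xi_m(t)\cdot(x-x_m(t))$. All the $f_m$ are supported in one tube $Y\subset O$ with $|Y|\lesssim\nu^{(d-1)/2}$. Each $f_m$ is supported in a set of measure $O(h^{(d-1)/2})$, and for fixed $x$ the variable $t$ ranges over an interval of length $O(\delta h^{1/2})$.

On that interval, $\partial_t\Phi_m=-\nabla V(x_m)\cdot(x-x_m)=O(\delta h^{1/2})$. So $\Phi_m/h$ varies by $O(\delta^2)$, the integral has no cancellation, and $\|f_m\|\gtrsim1$.

The computation \eqref{eq:packet} gives $(ih\partial_t-P+E_0)\psi_m=O(h)$ pointwise. After an integration by parts in $t$, we get $\|(P-E_0)f_m\|\lesssim h$.

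Finally, $|\langle\psi_m(t),\psi_n(t')\rangle|\lesssim h^{d/2}\langle h^{-1/2}(z_m(t)-z_n(t'))\rangle^{-2d-1}$. By \eqref{eq:sep}, $|\langle f_m,f_n\rangle|\lesssim\langle m-n\rangle^{-2d}$, and Schur's test gives $\sum|f_m\rangle\langle f_m|\lesssim1$.

Lemma~\ref{lem:transfer} with $\kappa=1$ now yields the lower bound $N\nu^{-(d-1)\sigma/2}$, at an energy $E=E_0+O(h)$. This completes the proof of Theorem~\ref{thm:2}. \qed

\begin{rmk}
The case $q=\infty$ of Theorem~\ref{thm:1}, together with \eqref{eq:ext} for $r=\infty$, gives $\operatorname{rank}\Pi_{E,h}=\int\rho_{\Pi_{E,h}}\lesssim h^{1-d}$ for small $h$. We can therefore describe all admissible exponents. Let $(x_0,E_0)$ be as in Theorem~\ref{thm:2}, with $\nabla V(x_0)\ne0$ in the case {\rm(TP)}, and let $O$ and $I$ be small. Then \eqref{eq:goal} holds on $\Omega=O$, uniformly for $E\in I$ and small $h$, if and only if
\[
s\ge s_\cond\qquad\text{and}\qquad2s\ge(d-1)\Big(1-\frac1\alpha\Big).
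\]
Necessity is Theorem~\ref{thm:2} with $N=1$ and $N\sim h^{1-d}$. Sufficiency follows from Theorem~\ref{thm:1}, the rank bound and H\"older's inequality.
\end{rmk}

\end{document}
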